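\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\bt}{\bar\tau}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\begin{document}

\title{Splash singularities for the two-phase Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the interface between two viscous fluids in a porous medium can touch itself in finite time, with gravity as the only force and no surface tension. For every small enough positive viscosity ratio there is a real analytic solution of the Muskat problem which leaves a flat layer at $t=-\infty$ and pinches off at one point per period. The slopes stay small and the curvature blows up. One side of the layer is Rayleigh-Taylor unstable. We show that some instability is necessary: for arbitrary positive viscosities, a stable interface cannot close off a pocket of fluid, even if it loses its regularity.
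\end{abstract}

\section{Introduction}

This paper shows that the 2D Muskat problem for two fluids with positive viscosities has solutions whose interface self-intersects in finite time. They start arbitrarily close to a flat equilibrium and are real analytic until the collision.

Castro, C\'ordoba, Fefferman and Gancedo \cite{CCFG} found splash singularities when one of the two regions is dry, after the construction for water waves in \cite{CCFGG}. In both problems the approaching arcs are separated by vacuum. A conformal map pulls them apart, and the splash becomes a regular time for the transformed equation. This device is lost when there is a second fluid, however small its viscosity. That fluid has to be expelled from the gap, and it acts on both arcs at every scale down to the contact point.

Let us recall the equations. Two immiscible fluids fill the plane, with constant viscosities $\mu_1,\mu_2>0$ and densities $\rho_1,\rho_2$. If $\mu$ and $\rho$ are the corresponding step functions, the velocity $\mathbf v$ and the pressure $p$ satisfy
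\begin{equation}\label{Darcy}
\mu\mathbf v=-\nabla p-(0,\rho),\qquad \nabla\cdot\mathbf v=0.
\end{equation}
The pressure and the normal velocity are continuous across the interface, which moves with that normal velocity. We take all quantities periodic in the horizontal variable $x$, with $\mathbf v$ square integrable over one period. Let $\dn$ and $\up$ denote the lower and upper sides of the interface, and let $n$ be the unit normal pointing to the upper side. The Rayleigh-Taylor function is
$$
\sigma=-(\nabla p^{\dn}-\nabla p^{\up})\cdot n .
$$
The problem is parabolic and locally well-posed when $\sigma>0$ \cite{CCG},\cite{BM}, and it is ill-posed in Sobolev spaces when $\sigma<0$ \cite{SCH}. Analytic solutions make sense in both regimes. Stable graphs can turn over into the unstable regime \cite{CCFGL} and then lose smoothness \cite{CCFG2}. On the half-plane, there are stable singularities for interfaces which initially touch the bottom \cite{Zl}.

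For one fluid, contact at a point is possible \cite{CCFG}, contact along an arc is not \cite{CP}, and there is a weak flow which continues through changes of topology \cite{AK}. For two fluids the earlier results go in the negative direction. When the viscosities are equal, C\'ordoba and Gancedo \cite{CG} ruled out the collapse of a volume of fluid between two graphs. Gancedo and Strain \cite{GS} ruled out contact at a point as long as the curvature is controlled. Similar obstructions hold for the two-fluid Euler equations \cite{FIL},\cite{CS}. These theorems leave open whether a two-fluid Muskat interface can self-intersect at all. To our knowledge, the literature contains no example for any pair of positive viscosities.

We use the geometry of \cite{CG},\cite{GS}. Fluid $2$ occupies a layer
\begin{equation}\label{layer}
D(t)=\{(x,y):F_-(x,t)<y<F_+(x,t)\},
\end{equation}
and fluid $1$ lies above and below it. The main result is the following.

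\begin{thm}\label{main}
There are $\ep_0>0$ and $C\geq1$ with the following property. Let $0<\ep=\mu_2/\mu_1\leq\ep_0$, $\rho_1\neq\rho_2$ and $h_\infty>0$. Then (\ref{Darcy},\ref{layer}) has a solution for $t\in(-\infty,0)$, with a period $L$ satisfying $C^{-1}\leq L\sqrt\ep/h_\infty\leq C$, such that:
\begin{enumerate}
\item[(a)] $F_\pm$ are real analytic in $\R\times(-\infty,0)$, $F_-<F_+$ and $|\pa_xF_\pm|\leq2\sqrt\ep$.
\item[(b)] As $t\to-\infty$, $F_\pm\to\pm h_\infty/2$ exponentially fast, uniformly in a complex strip around $\R$.
\item[(c)] As $t\to0$, $F_\pm$ converge uniformly, and the limits touch at exactly one point per period:
$$
C^{-1}\sqrt\ep\,\mathrm{dist}(x,L\Z)\leq F_+(x,0)-F_-(x,0)\leq C\sqrt\ep\,\mathrm{dist}(x,L\Z).
$$
\item[(d)] Let $h_{\min}(t)=\min_x(F_+-F_-)$. For $t$ close enough to $0$, the maximal curvature is comparable to $\sqrt\ep/h_{\min}(t)$, and
$$
\Big|\frac{\log h_{\min}(t)}{\log|t|}-1-\frac{3-\sqrt5}{\pi}\sqrt\ep\,\Big|\leq C\ep^{5/8}.
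$$
\end{enumerate}
\end{thm}

In these solutions $\sigma>0$ on one side of the layer and $\sigma<0$ on the other. The one-phase splash of \cite{CCFG} is stable everywhere, so one may ask for a stable example with two fluids. The second result excludes this, with constants that do not depend on the regularity of the curve.

\begin{thm}\label{stable}
Let $\mu_1,\mu_2>0$ and $\rho_1\neq\rho_2$. Suppose that the fluids are separated by a simple regular curve $z(s)$ with H\"older continuous tangent, $z(s+2\pi)=z(s)+(2\pi,0)$, on which $\sigma\geq0$. If a disc of radius $R$ is enclosed by an arc $z([s_1,s_2])$ and its chord, and $|z(s_1)-z(s_2)|\leq1$, then
$$
R\leq C|z(s_1)-z(s_2)|^{\gamma}.
$$
The constants $C,\gamma>0$ depend only on $\mu_2/\mu_1$.
\end{thm}

Theorem \ref{main} requires a large viscosity contrast, and we do not settle the case of equal viscosities.

The mechanism is as follows. Put $m=\sqrt\ep$. In a suitable frame both curves move upward, the lower one stably and the upper one unstably. We solve for the lower curve forward in time from a flat line, and for the upper curve backward in time from a corner of slope close to $m$. The corner slows the upper curve down, while the fluid in the gap tends to equalize the two speeds. Each effect has size $m$ per dyadic scale. Their sum over many scales is governed by a Riccati equation, which drives the ratio of the speeds at the neck close to $(\sqrt5-1)/2$. Hence the lower curve catches the upper one.

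Solving stable and unstable components in opposite time directions goes back to Duchon and Robert \cite{DR}, and singular Muskat solutions were obtained by time reversal in \cite{SCH}. The motion of a single corner was studied in \cite{KLV},\cite{GGHP}. Our task is to control the interaction of two curves uniformly as their distance tends to zero.

In section 2 we remove gravity by a change of frame. In section 3 we define a family of nearly touching curves. Section 4 estimates their velocity, and section 5 shows that it closes the gap. Section 6 contains a linear estimate. In section 7 we construct the solution, and in section 8 we prove that it is analytic. Theorem \ref{stable} is proved in section 9.

\section{Transformation to a moving frame}\label{frame}

The following reduction is classical \cite{ST}; see also \cite[section 7]{CCFG}. Let $\mu_1\neq\mu_2$, $\rho_1\neq\rho_2$ and $c_*=(\rho_1-\rho_2)/(\mu_1-\mu_2)$. Then $\rho_*=\rho-c_*\mu$ has the same value in both fluids, and Darcy's law reads
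$$
\mu\big(\mathbf v+(0,c_*)\big)=-\nabla(p+\rho_*y).
$$
Writing $\mathbf v+(0,c_*)=c_*\nabla^\bot\psi$, with $\nabla^\bot=(-\pa_y,\pa_x)$, we obtain
\begin{equation}\label{psi}
\nabla\cdot(\mu\nabla\psi)=0,\qquad \psi-x\ \mbox{ periodic in }x,\qquad\nabla(\psi-x)\in L^2 .
\end{equation}
Conversely, \eqref{psi} gives a solution of \eqref{Darcy}. The pressure is periodic because the integral of $\mu\psi_y$ over a horizontal period is independent of $y$ and vanishes at infinity. If $s$ is arc length from left to right, then
\begin{equation}\label{RT}
\sigma=(\rho^{\dn}-\rho^{\up})\,\pa_s\psi .
\end{equation}

For Theorem \ref{main} we may reflect in $y$ and rescale so that $c_*=1$, $\mu_1=1$, $\mu_2=m^2$ and the period is $2\pi$. In the moving frame the curves are $\Gamma_\pm=\{y=f_\pm\}$, with $f_\pm=F_\pm+t$, and they satisfy
\begin{equation}\label{contour}
\pa_tf_\pm=V_\pm,\qquad V_\pm=\Psi_\pm',\qquad\Psi_\pm(x)=\psi(x,f_\pm(x)).
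\end{equation}
A prime on a function means $\pa_x$. The functions $V_\pm$ have mean $1$, and a common vertical translation of the curves does not change them.

We use the standard theory of transmission problems \cite{LU}. If $f_-<f_+$ belong to $C^{2,\alpha}(\T)$, $0<\alpha<1$, then \eqref{psi} has a solution, unique up to a constant, which is $C^{2,\alpha}$ up to the boundary in each of the three regions. The one-sided traces of $\nabla\psi$ depend real analytically on $f_\pm$, as maps from $C^{2,\alpha}$ to $C^{1,\alpha}$. Indeed, moving the curves back to a fixed pair gives an invertible linear problem with coefficients analytic in $f_\pm$. All the estimates which are uniform in the gap will be proved below.

\section{A family of nearly touching curves}

From now on $m$ is small. The constants $c,C$, and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$, are absolute. We replace $t$ by the distance $\tau>0$ that the point $(0,f_-(0,t))$ has yet to travel. With $\langle x\rangle=\mathrm{dist}(x,2\pi\Z)$, set
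$$
\bt=\min\{\tau,1\},\qquad \delta=e^{-(\tau-\bt)/4},\qquad d=\min\{1,m\log(e/\bt)\},
$$
$$
r(x)=r(x,\tau)=\min\{1,\langle x\rangle+\tau\},\qquad Q(x,s)=\max\Big\{\frac{r(x)}{r(s)},\frac{r(s)}{r(x)}\Big\}.
$$
Here $r$ is the local length scale, and $d\delta$ will measure the relative speed of the curves. Notice that $m\leq d\leq1$. For a periodic function $u$ and a weight $\omega>0$ we define
$$
\|u\|_{j,\omega}=\sup_x\ \omega(x)^{-1}\,\|u(x+r(x)\,\cdot\,)\|_{C^{j,1/2}([-1/2,1/2])} .
$$
Weights multiply under products, and a derivative divides the weight by $r$. Direct integration gives
\begin{equation}\label{Qint}
\int_{|s-x|\geq r(x)/8}\frac{Q(x,s)^{3/4}}{|x-s|^2}\,ds\lesssim\frac1{r(x)},\qquad
\Big|\int_{x}^{x_1}\frac{Q(x,s)^{1/4}}{r(s)}\,ds\Big|\lesssim Q(x,x_1)^{1/4},
\end{equation}
the second for $x,x_1\in[0,\pi]$. Let $H$ be the Hilbert transform and $\Lambda=H\pa_x$, so that $\Lambda u(x)=\frac1\pi PV\!\int_\R\frac{u(x)-u(s)}{(x-s)^2}ds$. If $\omega(s)\lesssim Q(x,s)^{3/4}\omega(x)$ for all $x,s$, then
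\begin{equation}\label{Lam}
\|\Lambda u\|_{j,\omega/r}\lesssim\|u\|_{j+1,\omega},\qquad j=0,1.
\end{equation}
To see this, cut off $u$ at scale $r(x)$ around $x$. Use the H\"older boundedness of $H$ for the near part and \eqref{Qint} for the rest.

The rounded corner is described by the functions
$$
S=\frac2\pi\sum_{n\geq1}e^{-n\ell}\frac{\sin nx}{n}=\frac2\pi\arctan\frac{\sin x}{e^\ell-\cos x},\qquad
P=\frac2\pi\sum_{n\geq1}e^{-n\ell}\frac{\cos nx}{n}=-\frac2\pi\log|1-e^{-\ell+ix}|,
$$
$$
k=\Lambda S=-\pa_\ell S=-P'=\frac1\pi\,\frac{\sin x}{\cosh\ell-\cos x}.
$$
For $\tau/2\leq\ell\leq\tau$ we have $|1-e^{-\ell+ix}|\sim r$. Therefore
$$
|S|\leq1,\qquad\|S\|_{2,1}+\|k\|_{1,1/r}\lesssim\delta,\qquad P\geq-1,\qquad |P|\lesssim\delta\log(e/\bt).
$$
Let $Z$ solve
$$
\frac{dZ}{ds}=1-3Z+Z^2,\qquad Z(0)=0 .
$$
It increases to $Z_*=(3-\sqrt5)/2<0.39$, and $Z(s)\sim\min\{s,1\}$ for $s\geq0$. Moreover $P(0,\ell)>0$, and $P(0,\ell)\gtrsim\log(e/\tau)$ if $\tau\leq1$. Hence we can fix an absolute constant $c_0\in(0,1/8)$ such that
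\begin{equation}\label{Zb}
|Z(mP)|\lesssim d\delta,\qquad\mbox{and}\qquad Z(mP(0,\ell))\geq3c_0d\quad\mbox{if }\tau\leq1.
\end{equation}

We say that $(g,\phi_+,\phi_-)$ is \emph{admissible} at $\tau$ if $g\in\R$, the functions $\phi_\pm$ are odd and periodic, and
\begin{equation}\label{adm}
c_0\bt d\leq g\leq\bt/2,\qquad\|\phi_\pm\|_{1,1}\leq m^{5/4}\delta .
\end{equation}
Such a triple defines $\ell=\tau-g\in[\tau/2,\tau]$ and two even curves:
\begin{equation}\label{curves}
\theta_+=mS(\cdot,\ell)+\phi_+,\qquad\theta_-=\phi_-,\qquad
f_+=-\ell+\int_0^x\theta_+,\qquad f_-=-\tau+\int_0^x\theta_- .
\end{equation}
We have $|\theta_\pm|\leq2m$ and $\|\theta_\pm\|_{1,1}\lesssim m\delta$. The thickness $h=f_+-f_-$ satisfies
\begin{equation}\label{h}
h\sim g+mr,\qquad h\leq r,\qquad\|1/h\|_{2,1/h}\lesssim1 .
\end{equation}
Indeed, the upper bounds are immediate. Let $x\in[0,\pi]$. If $\tau\leq\min\{1,x\}$, then $S\geq c$ on $[x/4,x/2]$, so $h\geq g+cmx$. Otherwise $x\leq\pi\bt$ and $r\leq2\bt$. Then $h\geq g-2\pi m^{5/4}\bt\gtrsim g+mr$, because $g\geq c_0m\bt$. The bound for $1/h$ follows from $\|h'\|_{1,1}\lesssim m\lesssim h/r$.

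\section{Estimates for the velocity}

In this section and the next, $\tau$ and an admissible triple are fixed. We normalize $\psi$ to be odd in $x$. Let $a_\pm$ and $b_\pm$ be the traces of $\psi_x$ and $\psi_y$ on $\Gamma_\pm$ from outside the layer. Then $a_\pm$ are even, $b_\pm$ are odd, and
$$
V_\pm=a_\pm+\theta_\pm b_\pm .
$$
The function $w_\pm=a_\pm-ib_\pm$ is the trace of a holomorphic function. Its size can vary by an unbounded factor from one scale to another. We therefore measure it against its own envelope, in the spirit of \cite{Tao}:
$$
W(x)=\max_s\,Q(x,s)^{-1/4}\big(|w_+(s)|+|w_-(s)|\big).
$$
Then $W>0$, $|w_\pm|\leq W$ and $W(s)\leq Q(x,s)^{1/4}W(x)$. We also put
$$
N=m^2\,\frac{\Psi_+-\Psi_-}{h},\qquad Y=\max_x\frac{|V_+-V_-|}{W}\lesssim1 .
$$

\begin{prop}\label{ell}
We have $W\sim|V_+|+|V_-|$,
\begin{equation}\label{VN}
\|V_\pm'\|_{0,W/r}\lesssim m\delta,\qquad\|N\|_{2,\,m^2rW/h}\lesssim Y+m\delta,
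\end{equation}
and
\begin{equation}\label{struct}
V_\pm'=\pm\big(V_\pm\Lambda\theta_\pm+\Lambda N\big)+E_\pm,\qquad\|E_\pm\|_{0,W/r}\lesssim m^{3/2}\delta .
\end{equation}
\end{prop}

\begin{proof}
Consider the finite quantity
$$
X=\sum_\pm\big(\|a_\pm'\|_{0,W/r}+\|b_\pm\|_{1,W}\big).
$$
We have $\|V_\pm'\|_{0,W/r}\lesssim X$ and $\|a_\pm\|_{1,W}+\|V_\pm\|_{1,W}\lesssim1+X$. By \eqref{Qint}, the evenness of $a_\pm$ and $V_\pm$, and $|b_\pm|\leq XW$,
\begin{equation}\label{osc}
|w_\pm(s)-w_\pm(x)|+|V_\pm(s)-V_\pm(x)|\lesssim XW(x)Q(x,s)^{1/4},\qquad x,s\in\R.
\end{equation}
Since $\Psi_+-\Psi_-$ is periodic and vanishes at $0$,
\begin{equation}\label{jump}
\|\Psi_+-\Psi_-\|_{2,rW}\lesssim Y+X\lesssim\delta+X .
\end{equation}
The last inequality is trivial if $\tau\leq1$. If $\tau\geq1$, it holds because $W$ is constant and $V_+-V_-$ has mean zero.

\smallskip
\emph{Step 1: the layer.} Let $J=(\Psi_+-\Psi_-)/h$, so that $\|J\|_{2,rW/h}\lesssim Y+X$. In the layer write
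$$
\psi=\Psi_-+(y-f_-)J+R .
$$
Then $R$ is periodic, vanishes on $\Gamma_\pm$, and satisfies
$$
-\Delta R=V_-'-\theta_-'J-2\theta_-J'+(y-f_-)J''.
$$
As $mr\lesssim h\leq r$, the right-hand side is $O((Y+X)W/r)$ in $C^{1/2}$ at the scale $h$.

Put $\omega=h^2W/r$, and let $M=\max|R|/\omega$ be attained over the point $x_0$. Let $h_0=h(x_0)$, let $A$ be a large constant, and take $m$ small compared with $1/A$. For $|x-x_0|\leq Ah_0$ the layer lies in a strip $|y-y_0|\leq h_0$, and $h\sim h_0$. Also $Q(x,x_0)\lesssim A$ there, since $h_0\leq\bt/2+Cmr(x_0)$. Thus $\omega\lesssim A^2\omega(x_0)$ in this region. We compare $\pm R$ with a positive combination of
$$
\cosh\frac{x-x_0}{2h_0}\,\cos\frac{y-y_0}{2h_0}\qquad\mbox{and}\qquad h_0^2-(y-y_0)^2 .
$$
This gives $M\leq CA^2(e^{-A/2}M+Y+X)$. Fixing $A$ large, we get $M\lesssim Y+X$. Boundary Schauder estimates at the scale $h$ now yield
$$
h^{-1}|\nabla R|+|\nabla^2R|+h^{1/2}[\nabla^2R]_{1/2}\lesssim(Y+X)W/r .
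$$
Since $r/h\lesssim1/m$, the traces satisfy $\|\nabla R|_{\Gamma_\pm}\|_{1,W}\lesssim m^{-1/2}(Y+X)$.

The quantity $\mu(\psi_y-\theta_\pm\psi_x)$ is continuous across $\Gamma_\pm$. Hence
$$
b_\pm-\theta_\pm a_\pm=m^2\big[(1+\theta_\pm^2)J-\theta_\pm V_\pm+(R_y-\theta_\pm R_x)|_{\Gamma_\pm}\big],
$$
and \eqref{jump} gives
\begin{equation}\label{robin}
\|b_\pm-\theta_\pm a_\pm-N\|_{1,W}\lesssim m^{3/2}(\delta+X),\qquad\|N\|_{1,W}\lesssim m(\delta+X).
\end{equation}

\smallskip
\emph{Step 2: the outer regions.} We drop the subscript $\pm$ and write $z(x)=x+if(x)$. The complex derivative of $\psi_x-i\psi_y$ decays exponentially away from the curve and has trace $w'/z'$. The Plemelj formula gives
\begin{equation}\label{plemelj}
w'(x)=\pm\frac i\pi PV\!\int_\R\frac{z'(x)\,w'(s)}{z(x)-z(s)}\,ds=\pm i\Lambda w(x)+\mathcal R(x),
\end{equation}
where
$$
\mathcal R(x)=\pm\frac i\pi\int_\R\pa_x\mathcal L(x,s)\,w'(s)\,ds,\qquad\mathcal L(x,s)=\log\Big(1+i\,\frac{f(x)-f(s)}{x-s}\Big).
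$$
We claim that
\begin{equation}\label{Rest}
\|\mathcal R\|_{0,W/r}\lesssim mX .
\end{equation}
Fix $x_0$, let $r_0=r(x_0)$, and consider $|x-x_0|\leq r_0/2$. Take a smooth cutoff $\chi$ at scale $r_0$, equal to $1$ for $|s-x_0|\leq2r_0/3$ and supported in $|s-x_0|\leq3r_0/4$. Split $w-w(x_0)=u_1+u_2$, with $u_1=\chi(w-w(x_0))$.

The difference quotient of $f$ is an average of $\theta$. Thus, for $s$ in the support of $\chi$, the function $\pa_x\mathcal L(\cdot,s)$ is $O(m/r_0)$ in $C^{1/2}$ at scale $r_0$. Since $\int|u_1'|\lesssim XW(x_0)$, the contribution of $u_1$ satisfies \eqref{Rest}. For $u_2$ we integrate by parts. The kernel
$$
\pa_s\pa_x\mathcal L=\frac{z'(x)z'(s)}{(z(x)-z(s))^2}-\frac1{(x-s)^2}
$$
obeys $|\pa_s\pa_x\mathcal L|+r_0|\pa_s\pa_x^2\mathcal L|\lesssim m|x-s|^{-2}$ on the support of $u_2$. Now \eqref{osc} and \eqref{Qint} prove the claim.

\smallskip
\emph{Step 3: conclusion.} The real part of \eqref{plemelj} is
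\begin{equation}\label{ab}
a_\pm'=\pm\Lambda b_\pm+\mathrm{Re}\,\mathcal R_\pm .
\end{equation}
By \eqref{Lam}, \eqref{robin} and \eqref{Rest} we find $X\lesssim m\delta+mX$. Therefore $X\lesssim m\delta$, and \eqref{VN} follows.

In the norm $\|\cdot\|_{0,W/r}$ we now have $V'-a'=(\theta b)'=O(m^2\delta)$ and $\Lambda b-\Lambda(a\theta)-\Lambda N=O(m^{3/2}\delta)$. Near any point $x_0$ write
$$
\Lambda(a\theta)-V\Lambda\theta=\Lambda\big((a-a(x_0))\theta\big)+(a(x_0)-V)\Lambda\theta .
$$
This is $O(m^2\delta)$ in the same norm, by \eqref{osc} and by \eqref{Lam} with the weight $W(x_0)Q(x_0,\cdot)^{1/4}$. So \eqref{ab} implies \eqref{struct}.

Finally, let $s$ attain the maximum which defines $W(x)$. By \eqref{osc},
$$
|w_+(x)|+|w_-(x)|\geq(1-Cm)W(x)Q(x,s)^{1/4}\geq W(x)/2 .
$$
As $|w_\pm-V_\pm|\lesssim mW$, we obtain $W\sim|V_+|+|V_-|$.
\end{proof}

\section{The sign of the velocity at the neck}

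Here we show that both curves move upward, and that the lower one is faster at the neck when $\tau\leq1$.

\begin{prop}\label{ratio}
We have $V_\pm>0$, $V_+\sim V_-\sim W$ and $Y\lesssim d\delta$. The function $\eta=1-V_+/V_-$ satisfies $|\eta|\leq2/5$ and
\begin{equation}\label{eta}
|\eta-Z(mP)|\lesssim m^{1/4}d\delta .
\end{equation}
\end{prop}

\begin{proof}
By symmetry we work on $[0,\pi]$. From \eqref{VN} and \eqref{Lam},
\begin{equation}\label{crude}
|\Lambda N|\lesssim m(Y+m\delta)W/r .
\end{equation}

\emph{Step 1: the value at $\pi$.} The functions $V_\pm$ have mean $1$, and $|V_\pm-V_\pm(\pi)|\lesssim m\delta W(\pi)r^{-1/4}$ by \eqref{osc}. Since $W\sim|V_+|+|V_-|$, it follows that
\begin{equation}\label{one}
W(\pi)\sim1,\qquad|V_\pm-1|\lesssim m\delta r^{-1/4}.
\end{equation}
The function $u=V_--V_+-mP$ is even and has mean zero, so $u(\pi)=\frac1\pi\int_0^\pi xu'dx$. By \eqref{struct}, \eqref{crude} and \eqref{one}, we have $|u'|\lesssim(m^{5/4}\delta+mY)r^{-5/4}$. Using $Z(s)=s+O(s^2)$, we obtain
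\begin{equation}\label{atpi}
|\eta(\pi)-Z(mP(\pi))|\lesssim m^{5/4}\delta+mY .
\end{equation}

\emph{Step 2: the interaction where the layer is a wedge.} Let $I=[\tau/m^2,m]$, which may be empty, and $I^c=[0,\pi]\setminus I$. Then $\int_{I^c}dx/r\lesssim\log(1/m)$. We claim that
\begin{equation}\label{wedge}
\Lambda N=-m(V_--V_+)k+O(m^{5/4}W/r)\qquad\mbox{on }I.
\end{equation}
Fix $x\in I$ and put
$$
j=V_+(x)-V_-(x),\qquad \omega(s)=W(x)Q(x,s)^{3/4}.
$$
By \eqref{Lam} it is enough to prove $\|N-mjS\|_{1,\omega}\lesssim m^{5/4}$. We estimate this function in $C^{1,1/2}$ at scale $r(s)$ around each $s\in[0,\pi]$.

If $Q(x,s)\geq m^{-1/2}$, then \eqref{VN} bounds it by $CmW(x)Q(x,s)^{1/4}\lesssim m^{5/4}\omega(s)$. If $Q(x,s)\leq m^{-1/2}$, then $\tau\lesssim m^{3/2}s$ and $s\lesssim m^{1/2}$. In this range \eqref{adm}, \eqref{curves} and \eqref{osc} give, in the same local norm,
$$
S=1+O(m^{1/2}),\qquad\frac{h(s)}{ms}=1+O(m^{1/4}),\qquad\frac{\Psi_+(s)-\Psi_-(s)}{s}=j+O(m\omega(s)).
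$$
Hence $N-mjS=O(m^{5/4}\omega(s))$, and \eqref{wedge} is proved.

\smallskip
\emph{Step 3: the Riccati equation.} Let $\mathcal E=(m^{5/4}\delta+mY\mathbf 1_{I^c})/r$. We insert \eqref{wedge} in \eqref{struct} on $I$, where $\delta=1$, and use \eqref{crude} on $I^c$. On all of $[0,\pi]$ this gives
\begin{equation}\label{ode}
V_+'=mk(2V_+-V_-)+O(\mathcal EW),\qquad V_-'=mk(V_--V_+)+O(\mathcal EW).
\end{equation}
Consider the largest interval in $[0,\pi]$ with right endpoint $\pi$ on which $V_->0$ and $|\eta|<1/2$. There $V_-\sim W$, and
$$
\eta'=-mk(1-3\eta+\eta^2)+O(\mathcal E).
$$
Since $P'=-k$, the difference $\xi=\eta-Z(mP)$ satisfies
$$
\xi'=mk\big(3-\eta-Z(mP)\big)\xi+O(\mathcal E).
$$
The factor in parentheses is at least $2$, and $k\geq0$. Therefore
$$
|\xi(x)|\leq|\xi(\pi)|+C\int_x^\pi\mathcal E(s)\exp\Big(-2m\int_x^sk\Big)ds .
$$
On $I$ we have $1/r\lesssim k$, so the part of the integral over $I$ is $O(m^{1/4})$. It is also $O(m^{5/4}\delta\log(e/\bt))$. The part over $I^c$ is at most a constant times
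$$
m^{5/4}\delta\min\{\log(1/m),\log(e/\bt)\}+mY\log(1/m).
$$
Together with \eqref{atpi}, these bounds give
$$
|\xi|\lesssim m^{1/4}(d\delta+Y)\lesssim m^{1/4}.
$$
Thus $|\eta|\leq2/5$ and $V_-\gtrsim W$ on the interval, which by continuity is all of $[0,\pi]$. Finally, \eqref{Zb} yields $Y\lesssim\max|\eta|\lesssim d\delta+m^{1/4}Y$. So $Y\lesssim d\delta$, and \eqref{eta} follows.
\end{proof}

The speeds with respect to $\tau$ are $U_\pm=V_\pm/V_-(0)$. We have proved that
\begin{equation}\label{U}
|(\log U_\pm)'|\lesssim m/r,\qquad 3/5\leq U_\pm(0)\leq2 .
\end{equation}
By \eqref{h}, $h\gtrsim(d\bt\,mr)^{1/2}$. Moreover $W\lesssim V_-(0)(r/\bt)^{1/4}$. Hence \eqref{VN} and $Y\lesssim d\delta$ give
\begin{equation}\label{gain}
\|N/V_-(0)\|_{2,(r/\bt)^{3/4}}\lesssim m^{3/2}\delta .
\end{equation}
This estimate will close the construction. It makes the interaction much smaller than the slope $m$, at the price of a weight which is integrable in $\tau$.

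\section{A linear estimate}

Fix $0<\tau_1<1<\tau_2$. The constants in this section and the next do not depend on $\tau_1,\tau_2$.

\begin{lem}\label{lin}
Let $U>0$ and $G$ be continuous on $\T\times[\tau_1,\tau_2]$. Assume that $U$ is even and satisfies \eqref{U}, and that $G$ is odd with $\|G\|_{0,1/r}\leq\delta$ for every $\tau$. Then each of the problems
$$
\pa_\tau u+U\Lambda u=UG,\quad u(\tau_1)=0,\qquad\mbox{and}\qquad\pa_\tau u-U\Lambda u=UG,\quad u(\tau_2)=0,
$$
has a unique continuous odd solution which is bounded in $C^{1,1/2}(\T)$. It satisfies $\|u\|_{1,1}\lesssim\delta$ for every $\tau$.
\end{lem}

\begin{proof}
We begin with the a priori estimate. Let $K_\mp=(4\pi\sin^2\frac{x\mp s}{2})^{-1}$, so that $K_-\geq K_+$ for $x,s\in(0,\pi)$. For odd $u$,
$$
\Lambda u(x)=PV\!\int_0^\pi(K_--K_+)(u(x)-u(s))\,ds+\frac{2u(x)}{\pi\sin x}.
$$
Suppose that $|u|/\delta$ has a positive maximum at $(x,\tau)$, with $x\in(0,\pi)$. Changing the signs of $u$ and $G$ if necessary, we assume $u>0$ there. Then $\Lambda u\geq2u/(\pi r)$. In the second problem $-\pa_\tau u\geq0$ at this point. In the first one, $\pa_\tau u\geq0$ if $\tau\leq1$. If $\tau>1$, then $U\geq1/2$ and $\pa_\tau u\geq-u/4\geq-Uu/2$. In every case
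$$
\frac\delta r\geq|G|\geq\Big(\frac2\pi-\frac12\Big)\frac ur .
$$
Thus $|u|\leq8\delta$ everywhere.

Let $M=\sup_\tau\|u\|_{1,1}/\delta$. Fix $(x_0,\tau_0)$ and rescale $x$ and $\tau$ so that $r(x_0,\tau_0)=1$. For $|x-x_0|\leq3/4$ and $|\tau-\tau_0|\leq1/8$ we have $r\sim1$ and $\delta\sim\delta_0:=\delta(\tau_0)$. Use the new time $ds=\pm U(x_0,\tau)d\tau$, oriented in the direction in which the problem is solved. By \eqref{U}, $U(x_0,\tau)\geq c$ in this range whenever $\tau\geq1/16$. We can therefore choose a time interval $0\leq s\leq s_0\leq1$ within the range, ending at $\tau_0$, such that either $s_0\geq c$ or $u=0$ at $s=0$.

Let $\chi$ be a cutoff equal to $1$ for $|x-x_0|\leq1/2$ and supported in $|x-x_0|\leq2/3$. With $q=U/U(x_0,\tau)$, we have on $\R$
$$
(\pa_s+\Lambda)(\chi u)=\chi(1-q)\Lambda u\pm\chi qG+[\Lambda,\chi]u .
$$
The function $1-q$ is $O(m)$ in $C^{1/2}$ on the support of $\chi$. The commutator has kernel $(\chi(x)-\chi(\tilde x))/(\pi(x-\tilde x)^2)$. Its $C^{1/2}(\R)$ norm is bounded by a constant times $\|u\|_{L^\infty}+\|u\|_{C^1(|x-x_0|\leq3/4)}$. By interpolation, for any $\nu>0$ the right-hand side has $C^{1/2}(\R)$ norm at most $(C(m+\nu)M+C_\nu)\delta_0$.

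On the Littlewood-Paley block of frequency $2^j$, the operator $e^{-s\Lambda}$ has $L^\infty$ norm at most $Ce^{-cs2^j}$. Duhamel's formula then gives
$$
\|\chi u(s_0)\|_{C^{1,1/2}}\lesssim s_0^{-3/2}\|\chi u(0)\|_{L^\infty}+\sup_s\|(\pa_s+\Lambda)(\chi u)\|_{C^{1/2}} .
$$
Taking the supremum over $(x_0,\tau_0)$, we find $M\leq C(m+\nu)M+C_\nu$. Hence $M\lesssim1$.

This also proves uniqueness. The coefficients $U^\lambda$, $0\leq\lambda\leq1$, satisfy the same hypotheses, and for $\lambda=0$ Duhamel's formula solves the problem. Existence follows by the method of continuity.
\end{proof}

\section{Applying a fixed point argument}

By the definition of $\tau$, we must solve
\begin{equation}\label{taueq}
\pa_\tau f_\pm=-U_\pm .
\end{equation}
For curves of the form \eqref{curves}, evaluation at $x=0$ gives
\begin{equation}\label{geq}
\frac{dg}{d\tau}=\eta(0,\tau),\qquad\mbox{that is,}\qquad\frac{d\ell}{d\tau}=U_+(0,\tau).
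\end{equation}
Given \eqref{geq}, identity \eqref{struct} shows that the $x$ derivative of \eqref{taueq} is equivalent to
\begin{equation}\label{phieq}
\pa_\tau\phi_\pm\pm U_\pm\Lambda\phi_\pm=B_\pm-\frac{E_\pm}{V_-(0)},
\end{equation}
where
$$
B_+=m\big(U_+(0)-U_+\big)k-\frac{\Lambda N}{V_-(0)},\qquad B_-=\frac{\Lambda N}{V_-(0)} .
$$
The functions $B_\pm$ and $E_\pm$ are odd. From \eqref{VN} and \eqref{osc} we get $\|U_+-U_+(0)\|_{1,(r/\bt)^{1/4}}\lesssim m$. With \eqref{gain} and \eqref{Lam}, this yields
\begin{equation}\label{B}
\|B_\pm\|_{1,\,r^{-1/4}\bt^{-3/4}}\lesssim m^{3/2}\delta .
\end{equation}

Let $\mathcal K$ be the set of triples $(g,\phi_+,\phi_-)$ in $C([\tau_1,\tau_2])\times C(\T\times[\tau_1,\tau_2])^2$ which are admissible at each $\tau$. It is nonempty, closed and convex. Given an element of $\mathcal K$, we compute $\eta,U_\pm,B_\pm,E_\pm$ from it and define a new triple $(\tilde g,\tilde\phi_+,\tilde\phi_-)$.

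First we set
$$
\tilde g(\tau)=\frac{\tau_1}4+\int_{\tau_1}^\tau\eta(0,s)\,ds .
$$
For $\tau\leq1$, \eqref{Zb} and Proposition \ref{ratio} give $2c_0d\leq\eta(0,\tau)\leq2/5$. Since $d$ is nonincreasing, $2c_0\tau d\leq\tilde g\leq2\tau/5$. For $\tau\geq1$ they give $-Cm^{5/4}\delta\leq\eta(0,\tau)\leq Cm\delta$, and so
$$
2c_0m-Cm^{5/4}\leq\tilde g\leq2/5+Cm .
$$
Thus $\tilde g$ satisfies \eqref{adm}.

Next we integrate the part of $B_\pm$ on which the weight is large. Let $\zeta=\zeta_0(|\sin(x/2)|/\tau)$, where $\zeta_0$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Then $\|\zeta\|_{1,1}\lesssim1$. On the support of $1-\zeta$ we have $r\sim\bt$ and $U_\pm\sim1$. Define
$$
\Theta_\pm(x,\tau)=-\int_\tau^{\tau_2}(\zeta B_\pm)(x,s)\,ds .
$$
These functions are odd and vanish for $\tau\geq1$. Let $r_0=r(x_0,\tau)$ and $|x-x_0|\leq r_0/2$. Only the times $s\leq2r_0$ contribute to the integral, and $r(x_0,s)\geq r_0$. Since $r_0^{-1/4}\int_0^{2r_0}s^{-3/4}ds\lesssim1$, estimate \eqref{B} implies
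$$
\|\Theta_\pm\|_{1,1}\lesssim m^{3/2}\delta .
$$
Now define $G_\pm$ by
$$
U_\pm G_\pm=(1-\zeta)B_\pm-\frac{E_\pm}{V_-(0)}\mp U_\pm\Lambda\Theta_\pm .
$$
By \eqref{B}, \eqref{struct}, \eqref{Lam} and $V_\pm\sim W$, we have $\|G_\pm\|_{0,1/r}\lesssim m^{3/2}\delta$. Let $u_\pm$ solve
$$
\pa_\tau u_\pm\pm U_\pm\Lambda u_\pm=U_\pm G_\pm,\qquad u_+(\tau_1)=0,\quad u_-(\tau_2)=0,
$$
and put $\tilde\phi_\pm=\Theta_\pm+u_\pm$. Lemma \ref{lin} gives
$$
\|\tilde\phi_\pm\|_{1,1}\leq Cm^{3/2}\delta\leq m^{5/4}\delta .
$$
This is the last smallness condition on $m$, and it fixes $\ep_0$.

We have defined a map from $\mathcal K$ to itself. For fixed $\tau_1,\tau_2$ its image is uniformly Lipschitz in $(x,\tau)$, hence precompact. The map is also continuous. Indeed, by interpolation, uniform convergence in $\mathcal K$ implies convergence of $f_\pm$ in $C^{2,1/4}$, uniformly in $\tau$. By section \ref{frame}, $\eta$, $U_\pm$, $\Theta_\pm$ and $G_\pm$ then converge uniformly. So do $u_\pm$, by compactness and uniqueness. Schauder's theorem provides a fixed point. It satisfies \eqref{geq} and \eqref{phieq}, hence \eqref{taueq}, on $[\tau_1,\tau_2]$.

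We let $\tau_1\to0$ and $\tau_2\to\infty$. On compact subsets of $(0,\infty)$ the curves are bounded in $C^{2,1/2}$, Lipschitz in $\tau$, and a positive distance apart. A diagonal subsequence converges to a solution of \eqref{taueq} on $(0,\infty)$ which is admissible at every $\tau$.

It remains to return to the physical time. Set
$$
t=-\int_0^\tau\frac{ds}{V_-(0,s)} .
$$
Since $V_-(0)\sim W(0)\gtrsim\bt^{1/4}$, the integral converges at $0$. By \eqref{one}, $t=-\tau+O(1)$ as $\tau\to\infty$. In the variable $t\in(-\infty,0)$, equation \eqref{taueq} is the Muskat equation \eqref{contour}.

As $U_\pm\lesssim\bt^{-1/4}$, the curves converge uniformly when $t\to0$. By \eqref{h} the limiting thickness is comparable to $m\langle x\rangle$, which is (c). The means of $F_\pm=f_\pm-t$ are constant in time, and their difference is comparable to $m$. As $t\to-\infty$, $F_\pm$ tend to these means exponentially fast in $C^{2,1/2}$. A vertical translation and the scaling $(x,y,t)\mapsto\lambda(x,y,t)$ give any prescribed $h_\infty$. By \eqref{RT} and $V_\pm>0$, the curve $\Gamma_-$ is stable and $\Gamma_+$ is unstable.

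To prove (d), let $\tau$ be so small that $d=1$. Then $\min h\sim\tau$ and $|f_\pm''|\lesssim m/\tau$, while
$$
f_+''(0)=\frac{2m}{\pi(e^\ell-1)}+O(m^{5/4}/\tau)\gtrsim m/\tau .
$$
This is the statement about the curvature. Next, \eqref{ode} and \eqref{eta} give
$$
\log\frac{V_-(\pi)}{V_-(0)}=\int_{mP(\pi)}^{mP(0)}Z(s)\,ds+O\big(1+m^{5/4}\log(1/\tau)\big).
$$
Here $P(0)=\frac2\pi\log(1/\tau)+O(1)$, and $Z$ tends to $Z_*$ exponentially. Hence, for $\tau$ small enough,
$$
\frac{\log V_-(0)}{\log\tau}=\frac{2Z_*}{\pi}m+O(m^{5/4}),\qquad
\frac{\log|t|}{\log\tau}=1-\frac{3-\sqrt5}{\pi}m+O(m^{5/4}),
$$
and (d) follows.

\section{Analyticity and end of the proof}

To complete (a) and (b) we apply Angenent's parameter trick \cite{An} to a boundary value problem in time. No uniformity in the gap is needed here.

We first write the equation for $\theta=(\theta_+,\theta_-)$ in quasilinear form. The mean thickness is fixed, so $\theta$ determines $\mathcal F(\theta)=(V_+',V_-')$. We extend $\mathcal F$ to functions with nonzero mean by subtracting the mean. The symbol $\equiv$ will mean equality up to a real analytic map from an open set of $\theta\in C^{1,1/4}$ into $C^{1/2}$.

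An integral operator on $\T$ whose kernel satisfies $|K|+|x-s||\pa_xK|\leq C$ maps $L^\infty$ into $C^{1/2}$. This applies to the commutator of $H$ with a $C^1$ function. It also applies to the periodization of $\pa_x\mathcal L$ when $f\in C^2$, including complex $f$ close to a real function.

Consider either curve, and let $w^{\up}=a^{\up}-ib^{\up}$ and $w^{\dn}=a^{\dn}-ib^{\dn}$ be the two traces of $\psi_x-i\psi_y$ on it. In the Plemelj formula for the layer, the other curve contributes a nonsingular kernel. Hence, as in \eqref{plemelj},
$$
(w^{\up})'\equiv iH(w^{\up})',\qquad(w^{\dn})'\equiv-iH(w^{\dn})' .
$$
On each side we have $(1+i\theta)w'=V'-b\theta'-i\big((b-\theta a)'+a\theta'\big)$. Multiplying the two relations by $1+i\theta$ and taking real parts, we find
$$
V'-b^{\up}\theta'\equiv\Lambda(b^{\up}-\theta a^{\up})+a^{\up}\Lambda\theta,\qquad
V'-b^{\dn}\theta'\equiv-\Lambda(b^{\dn}-\theta a^{\dn})-a^{\dn}\Lambda\theta .
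$$
We multiply by $\mu^{\up}$ and $\mu^{\dn}$ and add. Since $\mu(b-\theta a)$ has no jump and $(1+\theta^2)a=V-\theta(b-\theta a)$, the result is
\begin{equation}\label{quasi}
\pa_t\theta_\pm=\mathcal F_\pm(\theta)\equiv\beta_\pm\theta_\pm'\pm\kappa_\pm\Lambda\theta_\pm,\qquad
\kappa_\pm=\frac{1-m^2}{1+m^2}\,\frac{V_\pm}{1+\theta_\pm^2}>0,
\end{equation}
with $\beta=(\mu^{\up}b^{\up}+\mu^{\dn}b^{\dn})/(1+m^2)$. The coefficients are analytic maps from $C^{1,1/4}$ to $C^{1,1/4}$.

Let $\mathfrak h^{s}$ be the closure of $C^\infty(\T)$ in $C^s(\T)$. By \eqref{quasi}, $\mathcal F$ is analytic from $\mathfrak h^{4/3}$ to $\mathfrak h^{1/3}$. Its derivative is the diagonal operator $\beta_\pm\pa_x\pm\kappa_\pm\Lambda$ plus a remainder which is bounded from $C^{1,1/4}$ to $\mathfrak h^{1/3}$. On an interval $[t_1,t_2]\subset(-\infty,0)$ our solution belongs to
$$
\mathbb E=C([t_1,t_2];\mathfrak h^{4/3})\cap C^1([t_1,t_2];\mathfrak h^{1/3}).
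$$
We prescribe $\theta_-$ at $t_1$ and $\theta_+$ at $t_2$. Each diagonal equation is then parabolic in its own time direction, and has maximal regularity in $\mathbb E$. This follows by freezing coefficients from the estimate for $e^{-s\Lambda}$ in section 6, as a constant drift is only a translation; see also \cite{Lu}. By interpolation, the remainder has small norm on functions with zero boundary data when $t_2-t_1$ is small. Thus the linearized boundary value problem is invertible on short intervals.

Let $t_0\in(t_1,t_2)$ and take $\chi\in C_c^\infty(t_1,t_2)$ with $\chi(t_0)=1$. For small $\lambda\in\R^2$, the function $\theta^\lambda(x,t)=\theta(x+\lambda_1\chi(t),t+\lambda_2\chi(t))$ solves
$$
\pa_t\theta^\lambda=(1+\lambda_2\pa_t\chi)\mathcal F(\theta^\lambda)+\lambda_1\pa_t\chi\,\pa_x\theta^\lambda
$$
with the same boundary data, and it depends continuously on $\lambda$ in $\mathbb E$. By the analytic implicit function theorem, the dependence is analytic. Evaluating at $t_0$, we see that $\theta$ is real analytic in $(x,t)$. So are $F_\pm$, and (a) is proved.

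Finally, apply the same argument at $\theta=0$, on intervals of a fixed length, with the boundary data as additional parameters. For very negative $t_0$ it extends $\theta(\cdot,t_0)$ to a fixed complex strip, with a bound proportional to the $C^{4/3}$ norm of the data. That norm decays exponentially. This gives (b) and completes the proof of Theorem \ref{main}. \qed

\section{A remark on stable regimes}

In this section we prove Theorem \ref{stable}. We use the classical relation between planar conductivity equations and quasiconformal maps \cite{AN},\cite{AIM}.

Suppose first that $\mu_1\neq\mu_2$, and normalize $\mu_1\mu_2=1$. With the notation of section \ref{frame}, put $\Pi=-(p+\rho_*y)/c_*$ and $\Phi=\psi+i\Pi$. Then $\nabla\Pi=\mu\nabla^\bot\psi$, so $\Phi$ is $K$-quasiregular with $K=\max\{\mu_1,\mu_2\}$. Moreover $\Phi(z+2\pi)=\Phi(z)+2\pi$, and $\Pi\to\pm\infty$ as $y\to\pm\infty$.

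Therefore $\Phi$ induces a proper quasiregular map of the cylinder which is the identity on its fundamental group. By the Stoilow factorization \cite[chapter 5]{AIM}, this map is a quasiconformal homeomorphism followed by a proper holomorphic self-map of $\C\setminus\{0\}$. The latter is a monomial, and its exponent must be $\pm1$. Hence $\Phi$ is a $K$-quasiconformal homeomorphism of the plane. Such maps satisfy \cite[chapter 3]{AIM}
$$
\frac{|\Phi(z_1)-\Phi(z)|}{|\Phi(z_2)-\Phi(z)|}\leq C_K\max\{q^K,q^{1/K}\},\qquad q=\frac{|z_1-z|}{|z_2-z|}.
$$
Taking one of the points equal to $z+2\pi$, we obtain
\begin{equation}\label{holder}
C_K^{-1}\min\{q^K,q^{1/K}\}\leq|\Phi(z_1)-\Phi(z)|\leq C_K\max\{q^K,q^{1/K}\},\qquad q=|z_1-z| .
\end{equation}
If $\mu_1=\mu_2$, we take $\Phi(z)=z$, $\psi=x$ and $K=1$. Then \eqref{RT} and \eqref{holder} still hold.

By \eqref{RT}, the condition $\sigma\geq0$ makes $\psi$ monotone along the interface. Let $l=|z(s_1)-z(s_2)|\leq1$. The values of $\psi$ on the arc lie between its values at the endpoints. So \eqref{holder} bounds the oscillation of $\psi$ on the arc and the chord by $C_Kl^{1/K}$. As $\Phi$ is an open map, the same bound holds on each bounded component of their complement. On the other hand, by \eqref{holder} the image of a disc of radius $R$ contains a disc of radius $C_K^{-1}\min\{R^K,R^{1/K}\}$. It follows that $R\leq C_Kl^{1/K^2}$, which is Theorem \ref{stable}. \qed

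\medskip
In particular, suppose that a two-fluid solution has $\sigma\geq0$ for $t<T$ and that $z(\cdot,t)$ converges uniformly as $t\to T$. Then no closed subarc of the limit can wind around a point. The splash curves of \cite{CCFG} enclose a pocket, so they cannot be reached within the stable regime when both viscosities are positive.

\begin{thebibliography}{99}

\bibitem{AK} T. Alazard and H. Koch. The Hele-Shaw semi-flow. arXiv:2312.13678.

\bibitem{AN} G. Alessandrini and V. Nesi. Univalent $\sigma$-harmonic mappings. \emph{Arch. Ration. Mech. Anal.} 158 (2001).

\bibitem{An} S. Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin. \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.

\bibitem{BM} J. Bierler and B.-V. Matioc. The multiphase Muskat problem with general viscosities in two dimensions. arXiv:2202.12004.

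\bibitem{CCFG2} A. Castro, D. C\'ordoba, C. Fefferman and F. Gancedo. Breakdown of smoothness for the Muskat problem. \emph{Arch. Ration. Mech. Anal.} 208 (2013).

\bibitem{CCFG} A. Castro, D. C\'ordoba, C. Fefferman and F. Gancedo. Splash singularities for the one-phase Muskat problem in stable regimes. arXiv:1311.7653.

\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano. Finite time singularities for the free boundary incompressible Euler equations. \emph{Ann. of Math.} 178 (2013).

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and M. L\'opez-Fern\'andez. Rayleigh-Taylor breakdown for the Muskat problem with applications to water waves. \emph{Ann. of Math.} 175 (2012).

\bibitem{CCG} A. C\'ordoba, D. C\'ordoba and F. Gancedo. Interface evolution: the Hele-Shaw and Muskat problems. \emph{Ann. of Math.} 173 (2011).

\bibitem{CG} D. C\'ordoba and F. Gancedo. Absence of squirt singularities for the multi-phase Muskat problem. \emph{Comm. Math. Phys.} 299 (2010).

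\bibitem{CP} D. C\'ordoba and T. Pernas-Casta\~no. Non-splat singularity for the one-phase Muskat problem. arXiv:1409.2483.

\bibitem{CS} D. Coutand and S. Shkoller. On the impossibility of finite-time splash singularities for vortex sheets. \emph{Arch. Ration. Mech. Anal.} 221 (2016).

\bibitem{DR} J. Duchon and R. Robert. Global vortex sheet solutions of Euler equations in the plane. \emph{J. Differential Equations} 73 (1988).

\bibitem{FIL} C. Fefferman, A. D. Ionescu and V. Lie. On the absence of splash singularities in the case of two-fluid interfaces. \emph{Duke Math. J.} 165 (2016).

\bibitem{GS} F. Gancedo and R. M. Strain. Absence of splash singularities for surface quasi-geostrophic sharp fronts and the Muskat problem. \emph{Proc. Natl. Acad. Sci. USA} 111 (2014).

\bibitem{GGHP} E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano, S. V. Haziot and B. Pausader. Desingularization of small moving corners for the Muskat equation. \emph{Ann. PDE} 10 (2024).

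\bibitem{KLV} J. R. King, A. A. Lacey and J. L. V\'azquez. Persistence of corners in free boundaries in Hele-Shaw flow. \emph{European J. Appl. Math.} 6 (1995).

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva. \emph{Linear and Quasilinear Elliptic Equations}. Academic Press, 1968.

\bibitem{Lu} A. Lunardi. \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}. Birkh\"auser, 1995.

\bibitem{ST} P. G. Saffman and G. Taylor. The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid. \emph{Proc. Roy. Soc. London Ser. A} 245 (1958).

\bibitem{SCH} M. Siegel, R. Caflisch and S. Howison. Global existence, singular solutions, and ill-posedness for the Muskat problem. \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{Tao} T. Tao. Global regularity of wave maps I. Small critical Sobolev norm in high dimension. \emph{Int. Math. Res. Not.} (2001).

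\bibitem{Zl} A. Zlato\v s. The 2D Muskat problem II: Stable regime small data singularity on the half-plane. arXiv:2401.14660.

\end{thebibliography}

\end{document}
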